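\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calS}{{\mathcal S}}
\numberwithin{equation}{section}

\begin{document}

\title[A Weyl law for Kerr black holes]{A Weyl law for the quasinormal modes of rotating Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B34, 83C57, 34M60, 32U40}

\begin{abstract}
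Let $N(R)$ be the number of quasinormal modes with frequency $|\omega|\le R$ of the Teukolsky equation of spin $s$ on a Kerr black hole with parameters $0<a<M$. All angular modes and all overtones are counted, in the entire plane cut along the negative imaginary axis. We prove that $N(R)=cR^3+o(R^3)$, where $c=c(a,M)>0$ does not depend on $s$. This establishes, for every rotating subextremal Kerr black hole, the cubic law conjectured by Jaramillo, Macedo, Meneses-Rojas, Raffaelli and Al Sheikh. The proof has two parts:

\noindent (A) asymptotics for the Wronskians of the radial and angular Jost solutions at complex parameters, including the zero energy limit;

\noindent (B) an equidistribution theorem for the common zeros of these Wronskians, which rests on the independence of two families of elliptic periods.
\end{abstract}

\maketitle

\section{Introduction}

\noindent By Weyl's law, the number of eigenfrequencies below $R$ of a compact Riemannian three-manifold is
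\begin{equation}\label{eq:weyl}
\frac{\rm Vol}{6\pi^2}\,R^3+o(R^3).
\end{equation}
In an open system eigenfrequencies are replaced by resonances, which are complex. Asymptotics for their number in large discs are known only in special situations, such as the radial potentials of Zworski~\cite{Zw}. The resonances of a black hole are called quasinormal modes. On the basis of heuristic and numerical evidence for the Schwarzschild metric, Jaramillo--Macedo--Meneses-Rojas--Raffaelli--Al~Sheikh~\cite{JMM} conjectured that the quasinormal modes of a stationary black hole obey a power law like~\eqref{eq:weyl}. Their computations also suggested that the constant does not depend on the spin of the field.

The first rigorous results on the distribution of these modes concern strips below the real axis. See S\'a Barreto--Zworski~\cite{SZ} for spherical symmetry, and Dyatlov~\cite{Dy1}, \cite{Dy2} for Kerr--de Sitter. A strip accounts for about $R^2$ modes. J\'ez\'equel~\cite{Je} proved the upper bound $O(R^3)$ in discs for Schwarzschild--de Sitter. Hitrik--Zworski~\cite{HZ} obtained cubic asymptotics for that metric in a thin sector below the real axis, together with a cubic lower bound for Schwarzschild. Stucker~\cite{St2} recently proved the asymptotics in a thin sector for Schwarzschild. These cubic results all concern spherically symmetric metrics.

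The modes of the Kerr metric have been computed since the work of Teukolsky~\cite{Te} and Leaver~\cite{Le}. Spectral interpretations were given by Gajic--Warnick~\cite{GW} and Stucker~\cite{St1}. We know of neither a cubic upper bound nor a cubic lower bound for their number in the literature. There are two obstacles. The angular operator depends on the frequency and is far from self-adjoint. In addition, the long range of the radial potential creates a branch cut, near which the modes might concentrate.

Fix $0<a<M$ and $s\in\frac12\Z$, and put
\[
b=\sqrt{M^2-a^2},\quad r_\pm=M\pm b,\quad \Delta=(r-r_+)(r-r_-),\quad K=(r^2+a^2)\omega-am.
\]
At frequency $\omega$ and azimuthal number $m\in s+\Z$, the Teukolsky equation separates into
\begin{gather}
\big((1-x^2)S'\big)'+\Big(a^2\omega^2x^2-2a\omega sx+s+A-\frac{(m+sx)^2}{1-x^2}\Big)S=0,\label{eq:ang}\\
w''=Vw,\qquad V=\frac{\Delta(\lambda+s-4is\omega r)-(K-is(r-M))^2-b^2}{\Delta^2}.\label{eq:rad}
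\end{gather}
Here $\lambda$ is the separation constant, $A=\lambda-a^2\omega^2+2am\omega$, and $w$ is $\Delta^{(s+1)/2}$ times Teukolsky's radial function.

\begin{definition}\label{def:qnm}
Let $\Lambda=\{\omega\ne0:\ -\frac\pi2<\arg\omega<\frac{3\pi}2\}$. A triple $(\omega,\lambda,m)$ with $\omega\in\Lambda$ is a {\em quasinormal mode} if \eqref{eq:ang} has a nonzero bounded solution on $(-1,1)$, and \eqref{eq:rad} has a solution such that
\begin{gather}
(r-r_+)^{-\alpha}w\ \text{ is holomorphic at }r_+,\qquad \alpha=\frac{1-s}2-\frac{iK(r_+)}{2b},\label{eq:hor}\\
w\sim e^{i\omega r}r^{2iM\omega-s}\ \text{ as }r\to\infty,\quad \arg r=\tfrac\pi2-\arg\omega.\label{eq:inf}
\end{gather}
\end{definition}

In \eqref{eq:inf}, $w$ is continued from $(r_+,\infty)$ through large values of $|r|$. The radial and the angular conditions amount to the vanishing of two Wronskians $F(\omega,\lambda,m)$ and $G(\omega,\lambda,m)$, both holomorphic in $(\omega,\lambda)$. The {\em multiplicity} of a mode is their intersection multiplicity. At a simple angular eigenvalue $\lambda_{\ell m}(\omega)$ it is the order of the zero of $\omega\mapsto F(\omega,\lambda_{\ell m}(\omega),m)$. Let $N(R)$ be the number of modes with $|\omega|\le R$, counted with multiplicity.

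\begin{theorem}\label{thm1}
For all $0<a<M$ there is a constant $0<c(a,M)<\infty$ such that, for every $s\in\frac12\Z$,
\[
N(R)=c(a,M)\,R^3+o(R^3)\qquad\text{as }R\to\infty.
\]
Moreover, the measures $R^{-3}\sum\delta_{\omega/R}$, summed over all modes, converge vaguely on $\Lambda$. The limit is homogeneous of degree three, is independent of $s$, and gives mass $c(a,M)$ to $\Lambda\cap\{|z|\le1\}$.
\end{theorem}

The rotation need not be slow, and gravitational perturbations $s=\pm2$ are included. The constant is given by \eqref{eq:const} in terms of two plurisubharmonic functions built from elliptic integrals. We obtain neither a closed form for it nor a rate for the remainder. The hypothesis $a\ne0$ is used in the proof, notably at the cut.

Our starting point is the method of Schlag--Soffer--Staubach~\cite{SSS} for manifolds with conical ends. They reduce the spectral problem to the Wronskian of two Jost solutions of an equation with an inverse square tail. They compute this Wronskian by matching a perturbed zero energy solution with a perturbed Hankel function. A version of this matching which is uniform in the angular momentum shows here that every mode satisfies $1+|m|+|\lambda|^{1/2}\les|\omega|$. We may therefore rescale by $\omega=Rz$, $\lambda=R^2\zeta$, $m\approx R\mu$ and work with bounded parameters.

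We then match the Jost solutions along complex paths, as in the complex WKB method~\cite{Fe}, \cite{Ol}. The paths come from geodesics of a flat metric, so no classification of Stokes graphs is needed. After normalization, $R^{-1}\log|F|$ and $R^{-1}\log|G|$ converge to functions $u$ and $v$, off hypersurfaces on which an elliptic period is imaginary. (Such periods also govern the quantization conditions proposed by Aminov--Grassi--Hatsuda~\cite{AGH}.) One expects the modes to be distributed according to $dd^cu\wedge dd^cv$. This does not follow from the convergence alone, because $F$ might be abnormally small on $\{G=0\}$. We exclude that possibility by a monodromy argument and a maximum principle. A second monodromy argument shows that the limit has no mass on the cut. Pluripotential theory was applied to resonances of generic potentials, in a different way, by Christiansen~\cite{Ch} and Dinh--Vu~\cite{DV}.

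\section{The basic setup}

\noindent For $\omega$ on the logarithmic cover of $\C\setminus\{0\}$, let $f_+$ be the solution of \eqref{eq:rad} satisfying \eqref{eq:inf}. It is holomorphic in $(\omega,\lambda)$. Its asymptotics hold, and may be differentiated, in closed subsectors of $|\arg(-i\omega r)|<\frac{3\pi}2$, see \cite[Ch.~7]{Ol}. Let
\[
f_-=(r-r_+)^\alpha h(r),\qquad h(r_+)=1/\Gamma(2\alpha),
\]
be the Frobenius solution, which is entire in $(\omega,\lambda)$. It vanishes identically only if $2\alpha$ is a nonpositive integer and every solution satisfies \eqref{eq:hor}. Otherwise it spans the solutions satisfying \eqref{eq:hor}. Thus $F:=W(f_-,f_+)$ vanishes exactly when $f_+$ satisfies \eqref{eq:hor}.

In \eqref{eq:ang} we substitute $w=(1-x^2)^{1/2}S$, which removes the first order term. Let $G$ be the Wronskian of the two Frobenius solutions with exponents $\frac12(1+|m\pm s|)$ at $x=\pm1$.

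If $G=0$, then $A$ is an eigenvalue of $H_0-a^2\omega^2x^2+2a\omega sx$. Here $H_0$ is self-adjoint, with eigenvalues $\ell(\ell+1)-s(s+1)\ge0$, where $\ell-\max(|m|,|s|)=0,1,2,\ldots$. Estimating the norm of the perturbation, and then its numerical range, we find for some such $\ell$ that
\begin{gather}
\lambda=\ell(\ell+1)-s(s+1)+O\big(|\omega|^2+(1+\ell)|\omega|\big),\label{eq:spec1}\\
\lambda+2am\omega\in[0,\infty)+a^2\omega^2[0,1]+O(|\omega|).\label{eq:spec2}
\end{gather}

Consider a sequence of pairs $(R,m)$ with $R\to\infty$ and $m/R\to\mu\in\R$. Write
\[
\omega=Rz,\qquad\lambda=R^2\zeta,\qquad p=(z,\zeta).
\]
Both equations take the form $w''=R^2(Q+o(1))w$, with
\begin{equation}\label{eq:Q}
\begin{aligned}
Q_r&=P_r/\Delta^2,& P_r&=\zeta\Delta-\calK^2,\qquad \calK=(r^2+a^2)z-a\mu,\\
Q_\theta&=P_\theta/(1-x^2)^2,& P_\theta&=(\mu-az(1-x^2))^2-\zeta(1-x^2).
\end{aligned}
\end{equation}
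The error is uniform for bounded $p$ away from the poles, and is $o(1)|x-x_0|^{-2}$ near a pole $x_0$. In statements about both equations we omit the subscripts and call the variable $x$. Note that $s$ does not occur in \eqref{eq:Q}.

Solutions will be propagated by the following standard estimate.

\begin{lemma}\label{lem:ric}
Let $w''=qw$ along a piecewise $C^1$ path $x(t)$. Let $\psi\ne0$ be holomorphic along the path, with
\[
\Re(\psi\dot x)\ge c|\psi\dot x|>0,\qquad |q-\psi^2|+|\psi'|\le\eta|\psi|^2,
\]
where $0<\eps\le c\le1$ and $2\eta<c\eps$. If $w\ne0$ and $|w'/(\psi w)-1|\le\eps$ at one point, then both properties hold at all later points.
\end{lemma}

\begin{proof}
The function $g=w'/(\psi w)-1$ solves
\[
g'=-\psi g(2+g)+(q-\psi^2)/\psi-(1+g)\psi'/\psi.
\]
Where $|g|=\eps$, this gives $\frac12\frac{d}{dt}|g|^2\le|\psi\dot x|\,\eps\,(-2c\eps+\eps^2+2\eta)<0$.
\end{proof}

We call a solution {\em pure} at a point, with branch $\sqrt Q\ne0$, if $w'/(Rw)\to\sqrt Q$ there, uniformly for $p$ near the parameter in question. A compact path avoiding zeros and poles is {\em progressive} for a continuous branch $\sqrt Q$ if $\Re(\sqrt Q\,\dot x)>0$ on it. This condition is stable under small changes of $p$. By Lemma~\ref{lem:ric}, purity propagates forward along progressive paths, and
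\begin{equation}\label{eq:growth}
R^{-1}\log|w(x_2)/w(x_1)|\to\Re\int_{x_1}^{x_2}\sqrt Q\,dx.
\end{equation}
If $w_1,w_2$ are pure at $x$ with opposite branches, then
\begin{equation}\label{eq:match}
|W(w_1,w_2)|=(2+o(1))\,R\,\big|\sqrt Q\,w_1w_2\big|(x).
\end{equation}

\begin{lemma}\label{lem:frob}
Let $p$ be bounded, let $\alpha$ be an exponent at a pole $x_0$, and let $\kappa=\lim\alpha/R$. Let $w_\alpha=R^{2\alpha}(x-x_0)^\alpha h(x)$ be the Frobenius solution with $h(x_0)=1/\Gamma(2\alpha)$.
\begin{enumerate}
\item[(i)] In a fixed disc about $x_0$ one has $|R^{2\alpha}h|\le C^R$. Also $W(w_\alpha,w_{1-\alpha})=\pi^{-1}R^2\sin2\pi\alpha$.
\item[(ii)] If $\kappa\notin(-\infty,0]$, then $w_\alpha$ is pure in a punctured disc about $x_0$, with branch $\sqrt Q\sim\kappa/(x-x_0)$. On the universal cover of this punctured disc, $R^{-1}\log|w_\alpha|$ converges locally uniformly in $(x,p)$.
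\end{enumerate}
\end{lemma}

\begin{proof}
Take $x_0=0$. The equation reads $x^2w''=(\alpha(\alpha-1)+\sum_{j\ge1}b_jx^j)w$ with $|b_j|\le C^jR^2$. The Taylor coefficients of $h$ are $d_n/(n!\,\Gamma(n+2\alpha))$, where $d_0=1$ and
\[
d_n=\sum_{j=1}^nb_j\,d_{n-j}\prod_{i=1}^{j-1}(n-i)(n-1-i+2\alpha).
\]
By induction $|d_n|\le C^n(R+n)^{2n}$, with a larger $C$. Stirling's formula and the reflection formula give $|1/\Gamma(n+2\alpha)|\le C^{R+n}(R+n)^{-n-2\Re\alpha}$. Since $(R+n)^n/n!\le e^{R+n}$ and $(1+n/R)^{2|\alpha|}\le C^n$, the $n$th coefficient of $R^{2\alpha}h$ is at most $C^{R+n}$. The Wronskian is computed at $x=0$.

For (ii), the function $\tilde w=x^{-1/2}w_\alpha$ of $y=\log x$ solves $\tilde w_{yy}=R^2(\psi_0^2+o(1))\tilde w$, where $\psi_0=x\sqrt Q=\kappa+O(x)$. Choose $\mathbf v$ with $\Re\mathbf v>0$ and $\Re(\kappa\mathbf v)>0$. For $\Re y_0$ sufficiently negative, Lemma~\ref{lem:ric} applies with $\psi=R\psi_0$ on the half-lines $y_0+t\mathbf v$, $t\le0$, because $\tilde w_y/\tilde w\to\alpha-\frac12$ as $t\to-\infty$. This gives purity, and $h\ne0$ in a disc. By the maximum principle, $h'/(Rh)\to(\psi_0-\kappa)/x$ uniformly in that disc. Finally, $R^{-1}\log|R^{2\alpha}/\Gamma(2\alpha)|\to\Re\big(2\kappa(1-\log2\kappa)\big)$.
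\end{proof}

For our solutions, $\kappa=-i\calK(r_+)/(2b)$ at $r_+$ and $\kappa=|\mu|/2$ at $x=\pm1$.

Now let $z$ range over an annular sector on the logarithmic cover,
\[
D=\{Y^{-1}<|z|<Y,\ |\arg z-\tfrac\pi2|<\pi+\delta\},\qquad0<\delta\le\tfrac\pi4,
\]
and let $|\zeta|\le2L$. Choose $r_1$ so large that a branch of $\sqrt{Q_r}$ satisfies $|\sqrt{Q_r}+iz|\le|z|/4$ for $|r|\ge r_1$. Apply Lemma~\ref{lem:ric} on the rays $r+it/z$, traversed from $t=+\infty$ to $t=0$. We obtain
\begin{equation}\label{eq:f+}
f_+'/(Rf_+)\to-\sqrt{Q_r}\quad\text{uniformly on }\{|r|>r_1,\ |\arg(-izr)|<\pi/2\}.
\end{equation}
Fix $t_*>5Yr_1$ and put $r_*=it_*/z$. Define
\[
u_R=R^{-1}\log\big|R^{2\alpha}F/f_+(r_*)\big|,\qquad v_R=R^{-1}\log|G|,
\]
where the solutions in $G$ are normalized as in Lemma~\ref{lem:frob}. The normalizing factors are holomorphic and have no zeros for large $R$.

\begin{corollary}\label{cor:upper}
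The plurisubharmonic functions $u_R,v_R$ are bounded above uniformly in $R$. The sequence $v_R$ is bounded in $L^1_{\rm loc}(\C^2)$.
\end{corollary}

\begin{proof}
The upper bounds follow from Lemma~\ref{lem:frob}(i), Gronwall's inequality and \eqref{eq:f+}. For $v_R$ they hold on every bounded subset of $\C^2$. At $\omega=0$, equation \eqref{eq:ang} is hypergeometric. Up to a factor between $C^{-R}$ and $C^R$,
\[
|G|=\frac{R^{2n}}{|\Gamma(n+\nu)\Gamma(n-\nu)|},\qquad n=\max(|m|,|s|)+\tfrac12,\quad\nu^2=\lambda+(s+\tfrac12)^2.
\]
At $\nu=0$ this gives $v_R\ge-C$. So no subsequence tends to $-\infty$ locally uniformly, and the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Ho} applies.
\end{proof}

\section{The scattering theory at complex parameters}

We shall find progressive paths by means of the metric $|Q|^{1/2}|dx|$, for which we refer to Strebel~\cite{Str}. It is Euclidean in the coordinate $\phi=\int\sqrt Q\,dx$ and has cone angle $3\pi$ at a simple zero. A geodesic consists of straight segments which meet at zeros, with an angle of at least $\pi$ on either side. A segment is {\em vertical} if $\Re\phi$ is constant on it. A {\em saddle connection} is a segment whose ends are zeros and whose interior contains none.

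\begin{lemma}\label{lem:push}
A compact geodesic without vertical segments, which meets only simple zeros and does not end at one, can be made progressive by an arbitrarily small change near the zeros.
\end{lemma}

\begin{proof}
The three vertical rays at a zero bound three sectors of angle $\pi$. By the angle condition, the incoming and outgoing segments lie in different sectors. Any two of the three sectors are adjacent. Together with their common ray, they are mapped by $\phi$ onto a disc slit along a vertical radius, and they become its left and right halves. In the slit disc we join the two segments by a path on which $\Re\phi$ is strictly monotone.
\end{proof}

\subsection{The Wronskian at low energies}

The next lemma follows the matching scheme of \cite[Section 3]{SSS}. Because of the spin, a Whittaker function replaces the Hankel function.

\begin{lemma}\label{lem:low}
Consider a sequence $(\omega,\lambda,m,\nu)$ with
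\[
|\arg\omega-\tfrac\pi2|\le\tfrac{5\pi}4,\quad|m|\le\nu,\quad\omega=o(\nu),\quad\lambda+(s+\tfrac12)^2=\nu^2(1+o(1)).
\]
Suppose that either $\nu\to+\infty$, or $m$ and $\nu\ge|s|+\frac12$ are constant. Then $F(\omega,\lambda,m)\ne0$ from some point on.
\end{lemma}

\begin{proof}
We may pass to subsequences freely. We first show that, for real $r$,
\begin{equation}\label{eq:far}
\lim_{r\to+\infty}\ \limsup\ \nu^{-1}\big|rf_+'(r)/f_+(r)-\tfrac12+\nu\big|=0,
\end{equation}
where the upper limit is taken along the sequence. Put $y=\log r$ and $\xi=-i\omega r$. Then $\tilde w=r^{-1/2}f_+$ solves $\tilde w_{yy}=q\tilde w$, and expansion of \eqref{eq:rad} gives
\[
q=r^2V+\tfrac14=\nu^2+\xi^2+2s\xi+\big(O(|r|^{-1})+o(1)\big)(\nu^2+|\xi|^2).
\]
Come in from infinity along the ray $\arg r=-\frac23(\arg\omega-\frac\pi2)$, on which $|\arg\xi|\le\frac{5\pi}{12}$. Between $|r|=er_2$ and a large fixed real point $r_2$, follow a straight segment in the $y$-plane. On this path $\psi=-(\nu^2+\xi^2)^{1/2}$ satisfies the hypotheses of Lemma~\ref{lem:ric} with $c=\frac14$ and, pointwise,
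\[
\eta\les r_2^{-1}+o(1)+|\xi|/(\nu^2+|\xi|^2).
\]
If $\nu\to\infty$, this proves \eqref{eq:far}.

If $\nu$ is constant, the lemma applies where $|\xi|$ is large and where $|\xi|$ is small. Normalize $f_+$ at a large fixed value of $|\xi|$. Along a subsequence it converges, for $\xi$ in compact sets not containing $0$, to a nonzero solution of
\[
w_{\xi\xi}=\big(1+2s/\xi+(\nu^2-\tfrac14)/\xi^2\big)w.
\]
By the bound on its logarithmic derivative, the limit decays along the limiting ray. It is therefore a multiple of the Whittaker function $W_{-s,\nu}(2\xi)$. As $\xi\to0$ this function is asymptotic to $(2\xi)^{1/2-\nu}\,\Gamma(2\nu)/\Gamma(\nu+\frac12+s)$, and the coefficient is not zero. We can thus restart Lemma~\ref{lem:ric} at a small fixed value of $|\xi|$, and \eqref{eq:far} follows again.

\smallskip
\underline{Case 1:} $\nu$ and $m$ are constant.

\smallskip
Then $f_-$ converges to the zero energy solution. With $x=(r-r_+)/(2b)$, this is a nonzero multiple of
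\[
x^\alpha(1+x)^{1-s-\alpha}\,{}_2F_1(\tfrac12-s-\nu,\tfrac12-s+\nu;2\alpha;-x)/\Gamma(2\alpha).
\]
Its coefficient of $x^{1/2+\nu}$ at infinity is
\[
\frac{\Gamma(2\nu)}{\Gamma(\nu+\frac12-s)\,\Gamma(\nu+\frac12+iam/b)}\ne0.
\]
Comparison with \eqref{eq:far} at a large $r$ gives $F\ne0$.

\smallskip
\underline{Case 2:} $\nu\to\infty$ and $m/\nu\to\mu\ne0$.

\smallskip
Take $R=\nu$, so that $p\to(0,1)$ and $Q_r\to(\Delta-a^2\mu^2)/\Delta^2$. The limit has one simple zero $r_t$ in $(r_+,\infty)$, and the interval $(r_+,r_t)$ is vertical. Since $\kappa=ia\mu/(2b)$, the solution $f_-$ is pure near $r_+$. Start near $r_+$, slightly off the real axis, on the side where $\Re\phi<\Re\phi(r_t)$ for the branch of $f_-$. Go straight to $r_t$ and continue along the real axis. Both angles at $r_t$ are close to $\frac{3\pi}2$. By Lemma~\ref{lem:push}, $f_-$ is pure for real $r>r_t$, with the positive branch. Again \eqref{eq:far} gives $F\ne0$.

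\smallskip
\underline{Case 3:} $\nu\to\infty$ and $m/\nu\to0$.

\smallskip
With $R=\nu$ we have $Q_r\to1/\Delta$ and $\alpha=o(R)$. The function $\phi=\operatorname{arccosh}((r-M)/b)$ maps $\C\setminus(-\infty,r_+]$ onto the half-strip $\Re\phi>0$, $|\Im\phi|<\pi$. By \eqref{eq:far} and Lemma~\ref{lem:ric}, $f_+'/(Rf_+)\to-\phi'$ on $(r_+,\infty)$. Straight segments in the half-strip extend this to the whole slit plane.

Suppose that $F=0$ along the sequence. Then $h=(r-r_+)^{-\alpha}f_+$ is holomorphic in $|r-r_+|<2b$. After multiplication by constants, $R^{-1}\log|h|\to-\Re\phi$ at all nonreal points near $r=M$. These subharmonic functions are bounded above there by Gronwall's inequality. Hence $-\Re\phi$, extended continuously by zero on the real axis, is subharmonic near $M$. This is impossible, since it is not constant and has a maximum at $M$.
\end{proof}

\begin{corollary}\label{cor:low}
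If $F=G=0$ and $|\arg\omega-\frac\pi2|<\frac{5\pi}4$, then
\begin{equation}\label{eq:apriori}
1+|m|+|\lambda|^{1/2}\le C|\omega|.
\end{equation}
For each $m$ these common zeros are isolated.
\end{corollary}

\begin{proof}
Take $\ell$ from \eqref{eq:spec1}. Lemma~\ref{lem:low} with $\nu=\ell+\frac12$ excludes sequences of common zeros with $\omega=o(1+\ell)$. Thus $1+\ell\les|\omega|$, which gives \eqref{eq:apriori}. A curve of common zeros would project properly to the sector, by \eqref{eq:apriori}. The projection would be nonconstant, since the angular spectrum is discrete, and hence onto. This contradicts $|\omega|\ge1/C$.
\end{proof}

\subsection{The periods}

For the rest of this section $\mu\ne0$ is fixed. Let $\calD$ be the set of $p$ for which $z\,\calK(r_+)\calK(r_-)=0$, or one of the quartics $P_r,P_\theta$ has a multiple zero.

For $z\neq0$, the quartic $P_\theta$ has a multiple zero only when $\zeta$ equals $0$, $(\mu-az)^2$ or
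\[
\zeta_1:=-4a\mu z.
\]
At $\zeta=\zeta_1$,
\begin{equation}\label{eq:zeta1}
P_\theta=(\mu+az(1-x^2))^2,\qquad P_r=8Ma\mu zr-((r^2+a^2)z+a\mu)^2.
\end{equation}
A multiple zero of the second polynomial satisfies $z=Ma\mu/(2r^3)$ and $2r^3-3Mr^2+Ma^2=0$. Hence, apart from at most three values of $z\ne0$, the quartic $P_r$ has simple zeros at $\zeta=\zeta_1$. In particular $\calD$ is an algebraic curve.

A radial or angular {\em period} is a holomorphic germ $Z(p)=\int\sqrt Q\,dx$ off $\calD$, where the path joins two zeros of $P$ and varies continuously with $p$. It is half the integral over a cycle on the elliptic curve $y^2=P(x)$, and it can be continued along every path avoiding $\calD$. We call $Z$ {\em essential} if this cycle is nonzero in the homology of the compact curve. Since $\partial_\zeta Z=\pm\frac12\int dx/\sqrt P$, the derivative $\partial_\zeta Z$ determines the homology class. It vanishes nowhere if $Z$ is essential.

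A {\em lasso} about a point is a loop which approaches the point, circles it once, and returns along the same path.

\begin{lemma}\label{lem:mono}
Fix $z\ne0$ such that $P$ has simple zeros for all but finitely many $\zeta$. Suppose that at $\zeta_0$ it has a double zero and no zero of higher order. Then every nonzero homology class is taken to a linearly independent class by some lasso about $\zeta_0$.
\end{lemma}

\begin{proof}
The $j$-invariant has a pole at $\zeta_0$. So the monodromy of a lasso is, up to sign, unipotent and nontrivial, and it has exactly one invariant line. If the claim failed for a class, the whole monodromy orbit of that class would lie on this line. The line would then be invariant under all loops. In a basis adapted to it, the period ratio $\tau$ would be well defined modulo $\Z$. Thus $e^{2\pi i\tau}$ would be a bounded holomorphic function on a finitely punctured plane, hence constant. But $j$ is not constant.
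\end{proof}

\begin{lemma}\label{lem:indep}
Let $Z$ be an essential radial period.
\begin{enumerate}
\item[(i)] If $I$ is an essential angular period, then $dZ\wedge dI\not\equiv0$.
\item[(ii)] $\Re Z$ does not vanish on any nonempty open subset of the totally real plane $\Pi=\{z\in i\R,\ \zeta+2a\mu z\in\R\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $dZ\wedge dI\equiv0$, and fix $z$ outside a finite set. By \eqref{eq:zeta1} and Lemma~\ref{lem:mono}, some lasso about $\zeta_1$ takes $I$ to a period $\tilde I$ with an independent class. We may arrange that it avoids $\calD$. It returns $Z$ to itself, because $P_r$ has simple zeros at $\zeta_1$. Thus $dZ\wedge d\tilde I\equiv0$ as well. Now
\[
\partial_\zeta I=-\frac12\int\frac{dx}{\sqrt{P_\theta}},\qquad
\partial_zI=a\int\frac{(az-\mu-azx^2)\,dx}{\sqrt{P_\theta}}.
\]
Since $P_\theta$ is an even quartic, Legendre's relation shows that the period matrix of $dx/\sqrt{P_\theta}$ and $x^2dx/\sqrt{P_\theta}$ is invertible. Hence $dI\wedge d\tilde I\ne0$. This forces $dZ=0$, a contradiction.

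(ii) Suppose otherwise, and fix a suitable $z\in i\R$ outside a finite set. Reflection in the line $\zeta+2a\mu z\in\R$ is the map $\zeta^*=\bar\zeta-4a\mu z$, which exchanges $0$ and $\zeta_1$. By the reflection principle,
\[
Z(\zeta)=-\overline{Z(\zeta^*)}.
\]
At $\zeta=0$ the quartic $P_r=-\calK^2$ has two double zeros. By Lemma~\ref{lem:mono}, some lasso about $0$ changes the left-hand side. We may arrange that both it and its mirror image avoid $\calD$. The mirror image is a lasso about $\zeta_1$, so the right-hand side does not change. This is a contradiction.
\end{proof}

\subsection{The Wronskians at generic parameters}

Let $\calO=D\times\{|\zeta|<L\}$ and
\[
H=\{z:\Re\calK(r_+)=0\}=\{\Re z=a\mu/(r_+^2+a^2)\}.
\]

\begin{lemma}\label{lem:walls}
Let $p_0=(z_0,\zeta_0)\in\calO\setminus\calD$. In a neighborhood of $p_0$ the following holds.
\begin{enumerate}
\item[(i)] There are finitely many essential angular periods $I_k$ such that $v_R$ converges locally uniformly off $\bigcup\{\Re I_k=0\}$.
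\item[(ii)] If $z_0\notin H$, there are finitely many radial periods $Z_j$ such that $u_R$ converges locally uniformly off $\bigcup\{\Re Z_j=0\}$. Each $Z_j$ is essential or equals $\pi\calK(r_\pm)/b$ up to sign.
\end{enumerate}
The limits do not depend on $s$, and are bounded below by a constant independent of $p_0$.
\end{lemma}

\begin{proof}
Off $\calD$, the flat metric on the twice punctured plane is complete. Its cone angles exceed $2\pi$, so geodesics in the universal cover minimize length.

We first note that, for $p$ near $p_0$, paths of bounded length between zeros give only finitely many periods. Surround each zero at $p_0$ by two small concentric discs. Outside the inner discs the metrics are uniformly comparable. A path of bounded length therefore crosses the annuli a bounded number of times. Straightening it in the outer discs gives a homotopic path of bounded length for the metric at $p_0$. Finally, a ball in the universal cover contains only finitely many zeros.

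Near a pole write $\phi=\kappa\log\tau$, where $\tau$ is a local coordinate. For small $\tau_0$, the set $0<|\tau|\le\tau_0$ is a flat half-cylinder on which Lemma~\ref{lem:frob}(ii) applies.

(i) Here $\kappa=|\mu|/2>0$. The boundary circles of the two half-cylinders are vertical, and each Frobenius solution grows away from its pole. Take a shortest path between the two circles. It is a simple geodesic arc of bounded length, perpendicular to both. Its saddle connections are simple arcs between distinct zeros, so their periods are essential. Let $I_k$ be all the periods which arise in this way for $p$ near $p_0$.

If $\Re I_k(p)\ne0$ for all $k$, Lemma~\ref{lem:push} gives a simple progressive arc. Along it the solution from $-1$ stays pure. It arrives with the branch opposite to that of the solution from $1$. Extend the arc radially to the two poles. Every simple arc in $\C$ from $-1$ to $1$ is isotopic to $[-1,1]$. Winding about its own endpoint multiplies a Frobenius solution by a number of modulus one, since the exponents are real. Thus \eqref{eq:growth} and \eqref{eq:match} compute $|G|$, and $v_R$ converges uniformly near $p$. The integral in \eqref{eq:growth} is positive, and $\tau_0$ can be chosen uniformly on $\calO$. This gives the lower bound.

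(ii) Here $\kappa\notin\R$. In the universal cover, take the lift $X$ of the half-cylinder at $r_+$ which meets the base interval $(r_+,\infty)$. We identify $X$ with a half-plane by means of $\phi$, using the branch of $f_-$. There is a unit vector $\mathbf v$ pointing strictly into $X$ with $\Re\mathbf v<0$. Fix $x_0\in\partial X$, let $d$ be its distance from $r_*$, and consider the geodesic from $x_t=x_0+t\mathbf v$ to $r_*$.

This geodesic runs straight until it meets $\partial X$, say at $x'$. The triangle inequality gives $|x_t-x'|+|x'-x_0|\le t+2d$. Also $|x_t-x'|\ge t-\vartheta|x'-x_0|$, where $\vartheta<1$ is the cosine of the angle between $\mathbf v$ and the line $\partial X$. Hence $|x'-x_0|\le2d/(1-\vartheta)$. Fix $t$ so large that this implies $\Re\phi(x')>\Re\phi(x_t)$. Then the first segment is progressive for the branch of $f_-$. These choices can be made uniformly for $p$ near $p_0$, so the geodesic has bounded length.

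Next, follow the geodesic backward from $r_*$, with arclength $\sigma$ and with the branch $\sqrt{Q_r}\approx-iz$. Let $d\phi/d\sigma=e^{i\gamma}$. As long as $|r|\ge r_1$, the function $\xi=-izr$ satisfies $|d\xi/d\sigma-e^{i\gamma}|\le\frac12$, with $\xi(0)=t_*$. If $\cos\gamma\ge0$, then
\[
|\xi|\ge\max(t_*-2\sigma,\sigma/2)\ge t_*/5>|z|r_1,
\]
and the geodesic would never reach $X$. So the last segment is progressive for the branch opposite to that of $f_+$.

Let $Z_j$ be the periods of the vertical saddle connections which occur on these geodesics for $p$ near $p_0$. If $\Re Z_j(p)\ne0$ for all $j$, then Lemma~\ref{lem:push} and \eqref{eq:growth}--\eqref{eq:f+} show that $w_\alpha=R^{2\alpha}f_-$ is pure at $r_*$, and that
\[
u_R=R^{-1}\log\big(|w_\alpha|+|w_\alpha'|\big)(r_*)+o(1)
\]
converges uniformly near $p$. Since $\kappa\notin\R$, we have $|\sin2\pi\alpha|\ge1$ for large $R$. Moreover $|w_{1-\alpha}|+|w_{1-\alpha}'|\le C^R$ at $r_*$, uniformly on $\calO$. The Wronskian in Lemma~\ref{lem:frob}(i) now gives the lower bound.

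It remains to classify the $Z_j$. A vertical saddle connection does not cross itself. If its ends are distinct, its period is essential. If it is closed, it has angle $\pi$ on one side. On that side there is a parallel smooth vertical Jordan curve with the same period. Along this curve $Q_r\dot r^2<0$, so by the argument principle the number of enclosed zeros of $Q_r$ minus the number of enclosed poles is $-2$. Thus the curve encloses either one double pole and no zero, or both poles and two of the four zeros. In the first case the period is given by the residue. In the second it is essential.

All the limits were expressed through $Q$ and $\kappa$, which do not involve $s$.
\end{proof}

The exceptional sets in Lemma~\ref{lem:walls} have measure zero. Together with Corollary~\ref{cor:upper}, this gives the following statement.

\begin{corollary}\label{cor:uv}
For $\mu\ne0$, the sequences $u_R,v_R$ converge in $L^1_{\rm loc}(\calO)$ to bounded plurisubharmonic functions $u,v$. These depend on $\mu$, but neither on $s$ nor on the sequence $(R,m)$.
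\end{corollary}

\section{The counting estimates}

Let $dd^c=\frac i\pi\partial\bar\partial$ and $T_R=dd^cv_R$. Thus $T_R$ is $R^{-1}$ times the current of integration over the divisor of $G$. Its trace measure $\|T_R\|$ has locally bounded mass by Corollary~\ref{cor:upper}. By the Poincar\'e--Lelong formula and Corollary~\ref{cor:low},
\[
n_R:=dd^c(u_RT_R)=R^{-2}\sum_{F=G=0}\delta_{(\omega/R,\lambda/R^2)},
\]
where multiplicities are included. By \eqref{eq:spec2}, the supports of $T_R$ accumulate only on
\[
\calS=\{p:\ \zeta+2a\mu z\in[0,\infty)+a^2z^2[0,1]\}.
\]

For the moment $\mu\in\R$ is arbitrary. Let $B=\{|z-iy_0|<y_0/4\}$ with $y_0$ large. Then take $Y$ so large that $\bar B\subset D$, and finally take $L$ large. By \eqref{eq:apriori}, all common zeros over $D$ have $|\zeta|<L/2$. Put
\[
\calG=\{p\in\calO:\ z\in B\ \text{ or }\ |\zeta|\ge L/2\}.
\]

\begin{lemma}\label{lem:good}
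Every point of $\calG\cap\calS$ has a neighborhood on which the functions $u_R$ are pluriharmonic and uniformly bounded for large $R$.
\end{lemma}

\begin{proof}
Let $z\in B$ and $\zeta=t+\theta a^2z^2-2a\mu z$, with $t\ge0$ and $0\le\theta\le1$. With $\rho=r^2+a^2$,
\[
P_r=t\Delta-z^2(\rho^2-\theta a^2\Delta)+4Ma\mu zr-a^2\mu^2.
\]
For $r\ge r_+$ we have $\rho^2-\theta a^2\Delta\ge\rho^2/2$. Also $\Re(-z^2)\ge y_0^2/2$. So $\Re P_r>0$ on $[r_+,\infty)$ if $y_0$ is large. Since $\Re\kappa>0$, the real axis is progressive for the branch of $f_-$. By \eqref{eq:growth}--\eqref{eq:f+}, $u_R$ converges uniformly near $p$.

Next apply Lemma~\ref{lem:low} with $\nu=R|\zeta|^{1/2}$. For small $\eps$ and large $L$ and $R$, it shows that $F$ has no zeros on the connected open set
\[
D\times\{L/4<|\zeta|<2L,\ |\arg\zeta|<\eps\}.
\]
This set contains the part of $\calS\cap\calO$ where $|\zeta|\ge L/2$, and hence some of the points just treated. The functions $u_R$ are pluriharmonic and bounded above on it. Harnack's inequality completes the proof.
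\end{proof}

We extend these bounds to all of $\calO$ by the argument behind the Oka inequality of Forn{\ae}ss--Sibony~\cite{FS}.

\begin{lemma}\label{lem:oka}
{\rm(i)} The currents $u_RT_R$ and the measures $n_R$ have locally bounded mass in $\calO$.

{\rm(ii)} Let $D'\subset D$ be open and connected, and suppose that it meets $B$. Let $E$ be a positive $(1,1)$-current on $D'\times\{|\zeta|<L\}$ which vanishes near $\calG$ and satisfies $dd^cE\le0$. Then $E=0$.
\end{lemma}

\begin{proof}
Let $J\subset D'$ be compact, and let $B'\Subset B\cap D'$ be a disc. Take a smooth domain $D''\Subset D'$ containing $J$ and $\bar B'$. Let $g>0$ be its Green function with pole at the center of $B'$. Choose $\eta>0$ with $g>4\eta$ on $J$, and put
\[
f=\chi_1(z)\chi_2(\zeta)\big(g(z)-3\eta+\eta|z|^2/Y^2+\eta|\zeta|^2/L^2\big)_+^3.
\]
Here $\chi_1\ge0$ vanishes near the pole and equals $1$ outside $B'$. The function $\chi_2\ge0$ has compact support in $|\zeta|<L$ and equals $1$ for $|\zeta|\le L/2$. Extended by zero, $f$ is a nonnegative $C^2$ function of compact support. The form $dd^cf$ is nonnegative outside a compact subset of $\calG$. On $(J\times\{|\zeta|\le L/2\})\setminus\calG$ it dominates a positive multiple of the Euclidean form.

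In (ii) we have $\int E\wedge dd^cf=\int f\,dd^cE\le0$. So $E$ has no mass over $J$, and $J$ was arbitrary.

For (i), take $D'=D$ and a constant $C\ge\sup u_R$. Then
\[
\int(C-u_R)\,T_R\wedge dd^cf=-\int f\,dn_R\le0.
\]
On compact subsets of $\calG$, the mass of $(C-u_R)\|T_R\|$ is bounded by Lemma~\ref{lem:good}. It is therefore bounded on $J\times\{|\zeta|\le L/2\}$ as well. The bound for $n_R$ follows by testing against a cutoff function.
\end{proof}

From now on $\mu\ne0$, and $T=dd^cv$. For bounded plurisubharmonic functions, $dd^cu\wedge dd^cv:=dd^c(uT)$ is a positive measure which gives no mass to pluripolar sets, see Bedford--Taylor~\cite{BT}. We take $y_0$ and $Y$ large and $\delta$ small, depending on $\mu$. Then $H\cap D$ is a single chord, and both components of $D\setminus H$ meet $B$.

\begin{lemma}\label{lem:conv}
The measures $n_R$ converge vaguely on $\calO$ to $n^\mu:=dd^cu\wedge dd^cv$.
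\end{lemma}

\begin{proof}
By Lemma~\ref{lem:oka}(i) we may pass to a subsequence along which $u_RT_R\to uT-E$ and $n_R\to n$. Then
\begin{equation}\label{eq:E}
dd^cE=n^\mu-n,
\end{equation}
and it suffices to show that $E=0$.

By Hartogs' lemma, any continuous function which exceeds $u$ on a compact set also exceeds $u_R$ there for large $R$. Since $u$ is upper semicontinuous, it follows that $E\ge0$. The current $E$ vanishes on open sets where $u_R$ converges uniformly. It also vanishes where $v_R$ does, and off $\calS$, because there $T_R=0$ locally for large $R$. By Lemma~\ref{lem:good}, $E=0$ near $\calG$.

Let $Z$ be a holomorphic function and $\psi_\eps=\eps((\Re Z)^2+\eps^2)^{1/2}$. Then $\psi_\eps$ is plurisubharmonic and tends to zero in $C^1$. On $\{\Re Z=0\}$ we have $dd^c\psi_\eps=\frac i{4\pi}dZ\wedge d\bar Z$. Both $E$ and $dd^cE$ have locally finite mass. Hence, for every cutoff $\chi\ge0$,
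\[
\int\chi\,E\wedge dd^c\psi_\eps=\int\chi\psi_\eps\,dd^cE+O(\|\psi_\eps\|_{C^1})\to0.
\]
So $E\wedge i\,dZ\wedge d\bar Z$ has no mass on $\{\Re Z=0\}$. Applying this to two functions $Z,I$ and adding, we conclude that
\begin{equation}\label{eq:real}
E\ \text{ has no mass on }\ \{\Re Z=\Re I=0,\ dZ\wedge dI\ne0\}.
\end{equation}

Let $D'$ be a component of $D\setminus H$. Over $D'$ and off $\calD$, Lemma~\ref{lem:walls} places $\supp E$ locally in finitely many sets $\{\Re Z_j=\Re I_k=0\}$. By \eqref{eq:real}, it lies locally in the union of the sets $\{dZ_j\wedge dI_k=0\}$. These are proper analytic sets. For essential $Z_j$ this is Lemma~\ref{lem:indep}(i), and otherwise $dZ_j$ is a nonzero multiple of $dz$, while $\partial_\zeta I_k\ne0$. Thus $\supp E$ is pluripolar over $D'$, and $n^\mu$ gives it no mass. Since $dd^cE$ is supported in $\supp E$, equation \eqref{eq:E} yields $dd^cE\le0$ over $D'$. By Lemma~\ref{lem:oka}(ii), $E=0$ over $D'$.

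Consequently $E$ is supported over $H$. Now \eqref{eq:real}, with $Z=\calK(r_+)$ and $I=I_k$, shows that $\supp E\subset\calD$. As before $dd^cE\le0$, and Lemma~\ref{lem:oka}(ii) with $D'=D$ gives $E=0$.
\end{proof}

Being the limit of $n_R$, the measure $n^\mu$ does not depend on the auxiliary choices. By enlarging $Y$ and $L$ we define it over the whole of
\[
\bar\Lambda=\{z\ne0:\ -\tfrac\pi2\le\arg z\le\tfrac{3\pi}2\},
\]
where the two sides of the cut are kept distinct.

\begin{lemma}\label{lem:cut}
The measure $n^\mu$ has no mass over either side of the cut.
\end{lemma}

\begin{proof}
It is supported in $\supp dd^cu\cap\calS$. Over the cut, $\calS$ is contained in the plane $\Pi$ of Lemma~\ref{lem:indep}, and $\Re\calK(r_\pm)=-a\mu\ne0$. By Lemma~\ref{lem:walls}(ii), the support of $n^\mu$ over the cut and off $\calD$ therefore lies locally in finitely many sets $\Pi\cap\{\Re Z_j=0\}$ with $Z_j$ essential. The real analytic function $\Re Z_j|_\Pi$ extends to a holomorphic function near its domain in $\C^2$. By Lemma~\ref{lem:indep}(ii) the extension is not identically zero. So these sets are pluripolar, as is $\calD$.
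\end{proof}

To see that the limit is not zero, we compute it near the parameters of the retrograde equatorial photon orbit.

\begin{lemma}\label{lem:pos}
For each $\mu<0$, the support of $n^\mu$ contains a point with $z>0$.
\end{lemma}

\begin{proof}
On the curve $\zeta=(\mu-az)^2$, and with $\beta=\mu/z$,
\begin{align*}
P_\theta&=z^2x^2\big(\beta^2-a^2(1-x^2)\big),\\
P_r&=-z^2r\big(r^3+(a^2-\beta^2)r+2M(\beta-a)^2\big).
\end{align*}
By the intermediate value theorem, $(\beta+a)^3=27M^2(\beta-a)$ has a root $\beta<-a$. Let $p_0$ be the corresponding parameter, so that $z>0$. There
\[
P_r=-z^2r(r-r_0)^2(r+2r_0),\qquad r_0=3M\frac{\beta-a}{\beta+a}>3M.
\]
Thus $Q_r$ and $Q_\theta$ have double zeros at $r_0$ and $0$, respectively.

We use the universal deformation of a double zero of a quadratic differential \cite[Proposition 3.1]{HM}. It states that near such a zero, and for $p$ near $p_0$, there is a coordinate $\tau$, holomorphic in $p$, such that
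\[
Q\,dx^2=(\tau^2-e(p))\,d\tau^2,
\]
with $e$ holomorphic and $e(p_0)=0$. At $p_0$, the differentials $de_r$ and $de_\theta$ are nonzero multiples of $d_pP_r(r_0)$ and $d_pP_\theta(0)$. Now $P_\theta(0)=(\mu-az)^2-\zeta$ defines our curve. Along it, the $\beta$-derivative of the cubic factor of $P_r$ at $r_0$ is
\[
-2\beta r_0+4M(\beta-a)=2M(\beta-a)(2a-\beta)/(\beta+a)\ne0.
\]
Hence $(e_r,e_\theta)$ are local coordinates at $p_0$.

We claim that at $p_0$, for both equations, the two Jost solutions are pure with a common holomorphic branch $\phi'$ on the two halves of a path through the double zero, and that $\Re\phi$ has a nondegenerate maximum on the path at that zero. For the angular equation the path is $(-1,1)$. For the radial equation put $g=\sqrt{r(r+2r_0)}/\Delta$ and $\phi'=iz(r-r_0)g$, with $\phi(r_0)=0$. This is the branch of $f_+$ at infinity. Since $\calK(r_+)>0$, it is also the branch of $f_-$ at $r_+$. On the path $r+i\eps(r-r_0)/g(r)$, where $r$ ranges over a large compact subinterval of $(r_+,\infty)$,
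\[
\Re\phi=-\eps z(r-r_0)^2+O(\eps^3|r-r_0|^3),
\]
and this expansion may be differentiated. For small $\eps$, the claim follows from Lemma~\ref{lem:frob}(ii) and \eqref{eq:f+}.

Replacing $(\tau,e)$ by $(i\tau,-e)$ if necessary, we have $\phi=-\tau^2/2$ at $p_0$. The two halves of the path lie in opposite sectors of $\{\Re\phi<0\}$. Following straight segments in $\phi$, we see that the two solutions are pure at the real points $\tau=\pm\tau_0$, one at each, for small $\tau_0>0$. This holds uniformly for $p$ near $p_0$. If $e\notin[0,\infty)$, the interval $[-\tau_0,\tau_0]$ is progressive for the principal branch of $(\tau^2-e)^{1/2}$. By \eqref{eq:growth} and \eqref{eq:match}, and up to pluriharmonic terms,
\[
u=U(e_r),\qquad v=U(e_\theta),\qquad U(e)=\Re\int_{-\tau_0}^{\tau_0}(\tau^2-e)^{1/2}\,d\tau.
\]
These identities hold almost everywhere near $p_0$, and hence everywhere. Near a small positive value of $e$, the function $U$ is $\frac\pi2|\Im e|$ plus a harmonic function. So near $p_0$, the measure $n^\mu$ is a positive multiple of area on the quadrant $e_r\ge0$, $e_\theta\ge0$.
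\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\chi$ be continuous with compact support in $\bar\Lambda$. Put
\[
\Sigma(R,m)=R^{-2}\sum\chi(\omega/R),
\]
where the sum is over the modes with azimuthal number $m$. By \eqref{eq:apriori}, it vanishes unless $|m|\le CR$. It is bounded uniformly in $m$ for large $R$. Otherwise there would be a sequence, with $m/R$ convergent, contradicting Lemma~\ref{lem:oka}(i).

If $m/R\to\mu\ne0$, then Lemmas~\ref{lem:conv} and~\ref{lem:cut} give $\Sigma(R,m)\to\int\chi(z)\,dn^\mu$. We write $R^{-1}\sum_m\Sigma(R,m)$ as the integral of a step function of $\mu$. Dominated convergence yields
\[
R^{-3}\sum_{\text{all modes}}\chi(\omega/R)\to\int_\R\int\chi(z)\,dn^\mu\,d\mu=:\int\chi\,d\mathfrak n.
\]
The Radon measure $\mathfrak n$ on $\bar\Lambda$ is independent of $s$ by Corollary~\ref{cor:uv}. It has no mass on the cut by Lemma~\ref{lem:cut}, and it is not zero by Lemma~\ref{lem:pos}. Replacing $R$ by a fixed multiple of $R$ shows that it is homogeneous of degree three. Therefore it gives no mass to circles about the origin, and
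\begin{equation}\label{eq:const}
c(a,M):=\mathfrak n(\{|z|\le1\})=\int_\R\ \int_{z\in\Lambda,\ |z|\le1}dd^cu\wedge dd^cv\ d\mu
\end{equation}
is finite and positive. It follows that for every $0<\eps<1$,
\begin{equation}\label{eq:ann}
N(R)-N(\eps R)=(1-\eps^3)\,c(a,M)R^3+o(R^3).
\end{equation}
By Corollary~\ref{cor:low}, $N(R)$ is finite for each $R$. Summing \eqref{eq:ann} with $\eps=\frac12$ over dyadic scales gives $N(R)\les1+R^3$. Hence $N(\eps R)\les1+\eps^3R^3$, and the theorem follows from \eqref{eq:ann} by letting $\eps\to0$.
\end{proof}

\end{document}
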